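\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathrm{N}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathbf{p}}

\title{Prime-free moats in imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field and let $\theta>2/5$. We prove that one can walk to infinity on the primes $\pi$ of $\OK$ with steps of length at most $|\pi|^{\theta}$. More precisely, for some $\delta>0$, every connected set of diameter $R^{1-\delta}$ at distance about $R$ from the origin passes within $R^\theta$ of a prime. For a single point the known exponent is $0.53$, and the generalized Riemann hypothesis gives only $1/2$.
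\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\mathbb C$ be an imaginary quadratic field. Let $M_K(R)$ be the least $D$ for which there are prime elements $\pi_1,\dots,\pi_n$ of $\OK$ with
\[
|\pi_1|\le D,\qquad |\pi_{j+1}-\pi_j|\le D\quad(1\le j<n),\qquad |\pi_n|\ge R .
\]
Thus $M_K(R)$ measures the widest prime-free moat that must be crossed on the way from the origin to distance $R$. Gordon's Gaussian moat problem (see \cite{GWW}) asked whether $M_{\mathbb Q(i)}(R)$ is unbounded. This was recently proved by OpenAI \cite{OAI}, and Vardi's percolation model \cite{Var} predicts the order of magnitude $\sqrt{\log R}$.

The corresponding quantity for $\mathbb Q$ is the largest gap between primes. In the plane a gap has two analogues, the prime-free disc and the moat. Khale \cite{Kha} constructed large prime-free discs, by extending the method of Ford, Green, Konyagin, Maynard and Tao \cite{FGKMT}. In the opposite direction, Harman, Kumchev and Lewis \cite{HKL} showed that there is a prime within $O(1+|z|^{0.53})$ of every $z\in\mathbb C$, whence
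\[
M_K(R)\ll R^{0.53}.
\]
Lewis lowered this exponent to $0.528$ for $\mathbb Q(i)$ (see \cite[\S1.1]{JT}). Even the generalized Riemann hypothesis (GRH) does not take the exponent for discs below $1/2$.

A walk, however, can go around a hole. Merikoski \cite{Mer}, reporting on work in progress with Maynard, announced walks to infinity with growing steps (see \cite[\S2.1]{Oak}). We have not had access to that report and know of no published proof. As we recall it, the announced exponent is slightly below $1/2$ unconditionally and is $1/3+\eps$ under GRH, so the idea that walks can beat the bound for discs should be credited to them. We prove the following unconditional result.

\begin{theorem}\label{walk}
Let $K$ be an imaginary quadratic field and let $\theta>2/5$. There is an infinite sequence of distinct primes $\pi_j\in\OK$ with $|\pi_{j+1}-\pi_j|\le|\pi_j|^\theta$ for all $j$. In particular,
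\[
M_K(R)\ll_{K,\theta}R^{\theta}.
\]
\end{theorem}

This follows from a statement about arbitrary prime-free regions.

\begin{theorem}\label{curves}
Let $K$ and $\theta$ be as above. There is a $\delta>0$ such that, for all large $R$, every connected set $\Gamma\subset\{R\le|z|\le2R\}$ of diameter at least $R^{1-\delta}$ contains a point within $R^\theta$ of a prime of $\OK$.
\end{theorem}

For a circle about the origin, Theorem \ref{curves} concerns primes in intervals of length $X^{7/10+\eps}$ near $X=R^2$. For a ray it concerns sectors of area $X^{7/10+\eps}$. Better exponents are known in these two cases (see \cite[Chapters 7 and 11]{Har}), but here $\Gamma$ need have no regularity at all. We do not improve the lower bounds for discs or moats, and the exponent $2/5$ remains far from Vardi's prediction.

The main new tool is Lemma \ref{large}(c), a large sieve inequality for Hecke characters weighted by the Fourier transform of a measure on $\Gamma$. Elements of $K$ with small denominator are far apart, and a connected set cannot concentrate near such points. As a result, a two-parameter family of $T^2$ characters obeys the mean value theorem of a one-parameter family of size $T$. The nearest relatives of this inequality are the mean value theorem for sectors \cite[Chapter 11]{Har} and Heath-Brown's sparse mean value theorem \cite{HB18}. The latter applies to arbitrary sparse sets and has an additional term in the range needed here.

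\subsection{Organization}
Sections \ref{sec:notation}--\ref{sec:hecke} fix notation and collect known results. Section \ref{sec:sieve} proves the large sieve inequality. In Section \ref{sec:buchstab} we use Harman's sieve \cite{Har} to build a minorant for the primes, and we reduce both theorems to Theorem \ref{compare}. Section \ref{sec:packing} contains a combinatorial lemma which describes the products of Hecke polynomials that our estimates cannot handle. In Section \ref{sec:decomp} the minorant is written in terms of such products, and in Section \ref{sec:apply} we prove Theorem \ref{compare} by checking that none of them is of the exceptional kind.

\section{Notational conventions}\label{sec:notation}

Fraktur letters denote nonzero ideals of $\OK$, and $\N$ denotes the norm. We write $h_K$ for the class number and $w_K$ for the number of units. The functions $\mu$, $\Lambda$, the divisor function $d$ and the Dirichlet convolution $*$ are defined on ideals, and $g(\alpha)$ means $g((\alpha))$. Further:
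\begin{enumerate}
\item $\pp$ is the indicator function of the prime ideals, and $\pp[W](\mf n)=\pp(\mf n)W(\N\mf n)$;
\item $\rho_Y$ is the indicator function of the ideals with no prime factor of norm less than $Y$;
\item $B(z,r)$ is the closed disc with centre $z$ and radius $r$.
\end{enumerate}

We fix a small $\eps>0$ and put
\begin{gather*}
c=\tfrac{10}3+\eps,\qquad X=R^2=T^c,\qquad U=\exp\big((\log X)^{1/10}\big),\\
\LL=\exp\big((\log\log X)^4\big),\qquad Y_0=\exp\big(\log X/(\log\log X)^2\big).
\end{gather*}
Note that $U$ exceeds every fixed power of $\LL$. The parameter $R$ tends to infinity along a sequence, and $o(1)$ refers to this limit. Implied constants may depend on $K$, on $\eps$, and on arbitrary fixed constants $\eta,A>0$.

\section{Preliminaries}\label{sec:prelim}

\begin{lemma}\label{discs}
A disc of radius $r$ contains $O(1+r^2/\N\mf d)$ elements of the ideal $\mf d$. If $r\ge R^{2/5}$ and the disc lies in $\{0<|z|\le10R\}$, then the sum of $d(\alpha)^A$ over the $\alpha\in\OK$ in the disc is $\ll r^2(\log X)^{O_A(1)}$.
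\end{lemma}

\begin{proof}
Distinct elements of $\mf d$ are at least $(\N\mf d)^{1/2}$ apart, which gives the first claim. For the second, write $\mf n$ as a product of as few factors as possible, each either prime or of norm at most $(\N\mf n)^{1/4}$. The product of any two has norm greater than $(\N\mf n)^{1/4}$, so there are at most seven factors. Hence
\[
d(\mf n)^A\ll\sum_{\mf d\mid\mf n,\ \N\mf d\le(\N\mf n)^{1/4}}d(\mf d)^{7A},
\]
and we apply the first claim.
\end{proof}

Heath-Brown's identity \cite{HB82} gives, on ideals of norm at most $T^2$,
\begin{equation}\label{HB}
\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_0^{*j}*1^{*(j-1)}*\log\N,
\end{equation}
where $\mu_0$ is the restriction of $\mu$ to norms at most $T^{2/3}$.

Buchstab's function is defined by $u\omega(u)=1$ for $1\le u\le2$ and $(u\omega(u))'=\omega(u-1)$ for $u>2$. We use the standard numerical bounds \cite{CG}
\begin{equation}\label{omega}
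\omega(5)\ge0.56,\qquad \omega(u)\le0.568\quad(u\ge1.8).
\end{equation}

\section{Hecke characters and $L$-functions}\label{sec:hecke}

For $k\in\mathbb Z$ and $t\in\mathbb R$ let $\phi_{k,t}(z)=(z/|z|)^k|z|^{-2it}$. We consider the Hecke characters $\chi$ of conductor $(1)$ with $\chi((\alpha))=(\alpha/|\alpha|)^k$ for some $k=k(\chi)$. Each multiple $k$ of $w_K$ arises from exactly $h_K$ characters.

A \emph{frequency} is a pair $\xi=(\chi,t)$. We put $|\xi|=\max(|k(\chi)|,|t|)$ and $\xi(\mf a)=\chi(\mf a)\N\mf a^{-it}$. A set of frequencies is \emph{well spaced} if $|t-t'|\ge1$ for any two distinct members $(\chi,t)$, $(\chi,t')$ with the same character. For finitely supported $g$, orthogonality gives
\begin{equation}\label{orth}
\sum_{\alpha\ne0}g(\alpha)\phi_{k,t}(\alpha)=\frac{w_K}{h_K}\sum_{k(\chi)=k}\ \sum_{\mf a}g(\mf a)\chi(\mf a)\N\mf a^{-it}.
\end{equation}

The function $L(s,\chi)$ is entire, apart from a simple pole at $s=1$ when $\chi$ is trivial. Its gamma factor is $\Gamma(s+|k|/2)$.

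\begin{lemma}\label{Lfacts}
The following hold for $s=\sigma+it$ and $\xi=(\chi,t)$, the upper bounds being understood away from the pole.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $L(s,\chi)\ll(1+|\xi|)^{1-\sigma+\eta}$ for $0\le\sigma\le1$.
\item If $|\xi|\le2T$, then
\[
L(\tfrac12+it,\chi)\ll1+T^\eta\int_{|v|\le T^\eta}\Big|\sum_{\N\mf a\le T^{1+\eta}}\xi(\mf a)\N\mf a^{-1/2-\eta-iv}\Big|\,dv .
\]
\item $L(\frac12+it,\chi)\ll(1+|\xi|)^{1/3+\eta}$.
\item If $V$ is large, $|\xi|\le V$ and $\sigma\ge1-(\log V)^{-7/10}$, then $L(s,\chi)\ne0$, and $L$, $1/L$ and $L'/L$ are $\ll(\log V)^{O(1)}$.
\end{enumerate}
\end{lemma}

Part (a) is the convexity bound. Part (b) is the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}, with the weights written as Mellin integrals. Part (c) is due to S\"ohne \cite{Soh}. Part (d) is the usual consequence of Coleman's Vinogradov--Korobov estimates \cite[Theorems 1 and 2]{Col}; compare \cite[\S3.1]{JT}.

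\begin{lemma}\label{pointwise}
Let $g$ be $1$, $\mu$ or $\pp$. Let $W$ be supported in $[N/2,2N]$ with total variation $O(1)$, where $Y_0\le N\le X^2$. If $U\le|\xi|\le T$ and $|\tau|\le U/2$, then
\[
\sum_{\mf a}g(\mf a)W(\N\mf a)\N\mf a^{-i\tau}\xi(\mf a)\ll N/U .
\]
\end{lemma}

\begin{proof}
Apply Perron's formula and move the contour into the region of Lemma \ref{Lfacts}(d). This saves a factor $\exp(-(\log X)^{1/4})$. A pole occurs only for trivial $\chi$, and then it contributes $O(N/|t+\tau|)=O(N/U)$.
\end{proof}

\section{A large sieve for connected sets}\label{sec:sieve}

Call a probability measure $\nu$ on $\{R\le|z|\le2R\}$ \emph{diffuse} if
\begin{equation}\label{diffuse}
\sum_{s\in\mc S}\nu\big(B(s,4R/T)\big)\le T^{o(1)}\,Q/T,
\end{equation}
uniformly for $1\le Q\le T$ and for sets $\mc S\subset\mathbb C$ whose points are at least $R/Q$ apart. We write $\hat\nu(\xi)=\int\phi_{k(\chi),t}\,d\nu$. The next lemma is the only place where connectedness is used. Its proof is a tree construction of a familiar kind; compare \cite{BG}.

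\begin{lemma}\label{tree}
A connected set $\Gamma\subset\{R\le|z|\le2R\}$ of diameter $R^{1-o(1)}$ supports a diffuse measure.
\end{lemma}

\begin{proof}
Let $H=\lceil\log R\rceil$ and $\ell_i=\frac14(4H)^{-i}\operatorname{diam}\Gamma$. Start with any point of $\Gamma$ at level $0$. Give each point $x$ of level $i$ children $x_0,\dots,x_{H-1}\in\Gamma$ with $|x_j-x|=j\ell_i/H$. These exist because $\Gamma$ is connected, and they are at least $4\ell_{i+1}$ apart. All descendants of $x$ lie within $\frac32\ell_i$ of $x$. It follows that distinct points of level $i$ are at least $\ell_i$ apart.

Let $m$ be the first level with $\ell_m\le R/T$, and let $\nu$ be uniform on the $H^m$ points of that level. A disc of radius $4R/T$ contains $O(H^2)$ of them. Given $Q$ and $\mc S$, let $i\le m$ be the first level with $\ell_i\le R/Q$. The descendants of a point of level $i$ meet $O(1)$ of the discs in \eqref{diffuse}. The sum there is therefore
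\[
\ll H^{2}H^{i-m}\le H^24^m\ell_m/\ell_i .
\]
Finally $4^m=T^{o(1)}$, $\ell_m\le R/T$ and $\ell_i\ge R^{1-o(1)}/Q$.
\end{proof}

From now on $\nu$ is a diffuse measure. Parts (a) and (b) below are the analogues for $K$ of the mean value theorem and of Huxley's large values theorem \cite{Hux}.

\begin{lemma}\label{large}
Let $F(\xi)=\sum_{\N\mf a\le N}f(\mf a)\xi(\mf a)$ with $1\le N\le T^{O(1)}$, and let $G=\sum|f(\mf a)|^2$. Let $\Omega$ be a well-spaced set of frequencies with $|\xi|\le T$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{\xi\in\Omega}|F(\xi)|^2\le T^{o(1)}(N+T^2)G$.
\item If $|F|\ge V>0$ on $\Omega$, then $|\Omega|\ll GNV^{-2}\big(1+T^{2+o(1)}G^2V^{-4}\big)$.
\item $\sum_{\xi\in\Omega}|\hat\nu(\xi)|^2|F(\xi)|^2\le T^{o(1)}(N^2+NT)\max|f|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (c), split the ideals by class and into dyadic ranges, and multiply each class by a fixed ideal of the inverse class. Also split $\Omega$ into $h_K$ parts on each of which $k$ determines $\chi$. We may then assume that $F=\sum f(\alpha)\phi_{k,t}(\alpha)$, summed over $\alpha\in\OK$ with $M\le\N\alpha<2M$, where $M\ll N$.

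If $m$ is a finite complex measure on an annulus whose radii have bounded ratio, then
\begin{equation}\label{bessel}
\sum_{\Omega}\Big|\int\phi_{k,t}\,dm\Big|^2\ll T^2\,(|m|\times|m|)\big\{(z,z'):|z/z'-1|\le1/T\big\}.
\end{equation}
To see this, use the coordinates $(\log|z|,\arg z)$ and convolve $m$ with the uniform probability density on the square $[-\frac1{10T},\frac1{10T}]^2$. The transform of this density is $\gg1$ on $\Omega$. The convolution is supported in a strip of bounded width. By orthogonality in $k$ and the large sieve in $t$, the left side of \eqref{bessel} is bounded by a constant times the squared $L^2$ norm of the convolution. That is in turn bounded by the right side.

Taking $m=\sum f(\alpha)\delta_\alpha$ proves (a), because each $\beta$ has $O(1+M/T^2)$ neighbours $\alpha$ with $|\alpha/\beta-1|\le1/T$.

For (c), let $m$ be the multiplicative convolution of $\nu$ with $\sum f(\alpha)\delta_\alpha$. By \eqref{bessel} it suffices to bound
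\begin{equation}\label{pairs}
T^2\sum_{\alpha,\beta}\nu\big(B(z'\beta/\alpha,\,4R/T)\big)
\end{equation}
uniformly for $R\le|z'|\le2R$. Group the pairs according to $\gamma=\beta/\alpha$, and let $\mf q_\gamma=\{\alpha\in\OK:\alpha\gamma\in\OK\}$ be the denominator of $\gamma$. Consider the $\gamma$ with $Q\le\N\mf q_\gamma<2Q$, where $Q\ll M$ is a power of $2$. Each arises from $O(M/Q)$ pairs.

For distinct such $\gamma,\gamma'$, the ideal $(\gamma-\gamma')\mf q_\gamma\mf q_{\gamma'}$ is nonzero and integral, so $|\gamma-\gamma'|\ge1/(2Q)$. The centres $z'\gamma$ are thus at least $R/(2Q)$ apart. If $2Q\le T$, the measures of the corresponding discs add up to at most $T^{o(1)}Q/T$, by \eqref{diffuse}. If $2Q>T$, every point lies in $O(Q^2/T^2)$ of the discs. Hence \eqref{pairs} is at most
\[
T^{2+o(1)}\sum_Q\frac MQ\Big(\frac QT+\frac{Q^2}{T^2}\Big)\le T^{o(1)}(MT+M^2).
\]

For (b), suppose first that $k$ and $t$ range over intervals of length $T_0\in[1,T]$. The Hal\'asz--Montgomery inequality gives
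\[
|\Omega|^2V^2\ll G\sum_{\xi,\xi'\in\Omega}\Big|\sum_{\mf a}e^{-\N\mf a/N}\xi(\mf a)\overline{\xi'(\mf a)}\Big| .
\]
By Mellin inversion and Lemma \ref{Lfacts}(a), the inner sum is $\ll N1_{\chi=\chi'}e^{-|t-t'|}+T^{\eta}T_0$. Thus $|\Omega|\ll GNV^{-2}$ as long as $T_0\le T^{-2\eta}V^2/G$. Subdividing into boxes of this size proves (b). If $T^{-2\eta}V^2/G<1$, we use instead the trivial bounds $|\Omega|\ll T^2$ and $V^2\ll GN$.
\end{proof}

We call a function on ideals \emph{smooth of length $N$} if it has the form $W(\N\mf a/N)\N\mf a^{-i\tau}$, where $|\tau|\le U/2$ and $W$ is supported in $[\frac12,2]$ with $W^{(j)}\ll_j1$.

\begin{lemma}\label{smooth}
Let $Z(\xi)=\sum g(\mf a)\xi(\mf a)$, where $g$ is smooth of length $N\le T^{O(1)}$. Let $\Omega$ be well spaced, with $U\le|\xi|\le T$ and $|Z(\xi)|\ge N|\xi|^{-3}$ on $\Omega$. Then
\[
\max_\Omega|Z|\le N^{1/2}T^{1/3+o(1)},\qquad\sum_\Omega|\hat\nu|^2|Z|^2\le NT^{1+o(1)} .
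\]
\end{lemma}

\begin{proof}
Write $Z$ as a Mellin integral and move to the critical line. The pole contributes $O(N|\xi|^{-4})$, which is less than $|Z(\xi)|/2$. So on $\Omega$ we have
\[
Z(\xi)\ll N^{1/2}\Big(1+\int_{|v|\le T^\eta}\big|L(\tfrac12+i(t+\tau+v),\chi)\big|\,dv\Big).
\]
The first bound now follows from Lemma \ref{Lfacts}(c). For the second, insert Lemma \ref{Lfacts}(b), split the sum there into dyadic ranges $\N\mf a\asymp M\le T^{1+\eta}$, and absorb the shifts of $t$ into the coefficients. By Lemma \ref{large}(c), each range has weighted mean square at most $T^{o(1)}(M+T)$.
\end{proof}

\section{Buchstab argument}\label{sec:buchstab}

Let $\mc T\subset\mathbb R^2$ be the union of the five triangles
\begin{equation}\label{triangles}
\begin{aligned}
&x\le\tfrac{5r}7,\quad y\le\tfrac23,\quad x+(4-r)y\ge\tfrac{55}{21}&&(r=1,2),\\
&x\le\tfrac{4r}7,\quad y\le\tfrac47,\quad x+(5-r)y\ge\tfrac{58}{21}&&(r=1,2,3).
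\end{aligned}
\end{equation}
In the order listed, the least values of $y$ on them are $\frac{40}{63},\frac{25}{42},\frac{23}{42},\frac{34}{63},\frac{11}{21}$. In particular $y>\frac12$ on $\mc T$.

Below, $P$ and $Q$ are powers of $2$. Fix a smooth $\psi\ge0$ supported in $[\frac12,2]$ such that the functions $\psi_P(u)=\psi(u/P)$ add up to $1$ for $u\ge1$. Put
\[
\Psi(u)=1_{u\ge T^{1/2}}\sum_{P\le8\sqrt X}\psi_P(u).
\]
Let $\mc G$ be the set of pairs $(P,Q)$ with $T^{1/2}\le Q\le\frac12T^{2/3}$ and $4Q\le P\le\sqrt X$ for which the point $(\log P,\log Q)/\log T$ is at distance at least $\eps$ from $\mc T$. Our minorant is
\begin{equation}\label{minorant}
\rho^-=\rho_{T^{1/2}}-\pp[\Psi]*\rho_{T^{1/2}}+\sum_{(P,Q)\in\mc G}\pp[\psi_P]*\pp[1_{[Q,2Q)}]*\rho_{2Q}.
\end{equation}

Fix a smooth $f\ge0$ on $\mathbb C$, supported in the unit disc, with integral $1$. For small $r$ define $f_r(e^w)=r^{-2}f(w/r)$, where $|\operatorname{Im}w|\le\pi$. Set
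\[
S_r(g)=\int\sum_{\alpha\ne0}g(\alpha)f_r(\alpha/z)\,d\nu(z),\qquad r_0=T^{-1+\eps},\qquad r_1=U^{-4}.
\]
For $r\in\{r_0,r_1\}$, only those $\alpha$ with $|\alpha-z|\le4rR$ and $X/2\le\N\alpha\le5X$ contribute. Note that $R^{2/5}\le r_0R\le R^{2/5+O(\eps)}$.

\begin{lemma}\label{mean}
We have $\rho^-(\mf n)\le\pp(\mf n)$ for $X/2\le\N\mf n\le5X$. If $\eps$ is small enough, then $S_{r_1}(\rho^-)\gg X/\log X$.
\end{lemma}

\begin{proof}
Every term of \eqref{minorant} vanishes if $\mf n$ has a prime factor of norm less than $T^{1/2}$, and $\rho^-(\mf n)=1$ if $\mf n$ is prime. In the remaining case, let $m\ge1$ be the number of distinct prime divisors of $\mf n$ of norm at most $3\sqrt X$. The first two terms total at most $1-m$. In the third term, the prime of norm in $[Q,2Q)$ must be the unique prime factor of $\mf n$ of least norm. Each of the other $m-1$ primes then contributes at most $1$. This proves the first claim.

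Each term of \eqref{minorant} counts products of at most six primes of norm at least $T^{1/2}$. By Lemma \ref{Lfacts}(d), the prime ideal theorem holds in every ideal class and in regions of relative size $U^{-4}$. We apply it to the largest prime factor of the variable weighted by $\rho_{T^{1/2}}$ or $\rho_{2Q}$, and we sum over the other primes by partial summation, as for the rational integers \cite[Chapter 1]{Har}. This gives $S_{r_1}(\pp)\asymp X/\log X$ and
\[
\frac{S_{r_1}(\rho^-)}{S_{r_1}(\pp)}=J(\tfrac12)+\iint_{\mc D\setminus\mc T}\frac c{xy^2}\,\omega\Big(\frac{c-x-y}y\Big)dx\,dy+O(\eps)+o(1).
\]
Here the constant in $O(\eps)$ is absolute, $\mc D=\{\frac12\le y\le\frac23,\ y\le x\le\frac c2\}$, and
\[
J(y)=\frac cy\,\omega\Big(\frac cy\Big)-\int_y^{c/2}\frac cy\,\omega\Big(\frac{c-x}y\Big)\frac{dx}x .
\]
Differentiating $J$ shows that the double integral over the whole of $\mc D$ equals $J(\frac23)-J(\frac12)$. By continuity it is therefore enough to show, for $c=\frac{10}3$, that $J(\frac23)$ exceeds the integral over $\mc D\cap\mc T$. By \eqref{omega},
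\[
J(\tfrac23)\ge5\cdot0.56-5\cdot0.568\log\tfrac52>0.197 .
\]
The five triangles have total area
\[
\big(\tfrac2{21}\big)^2\big(\tfrac16+\tfrac18+\tfrac16+\tfrac14\big)+\tfrac1{196}<0.0116 .
\]
On $\mc D\cap\mc T$ we have $x\ge y\ge\frac{23}{42}$, or else $x\ge1$ and $y\ge\frac12$. So $xy^2>0.16$ there, and the argument of $\omega$ is at least $\frac{11}6$. The integral over $\mc D\cap\mc T$ is thus at most $0.0116\cdot\frac{10}3\cdot0.568/0.16<0.138$.
\end{proof}

It remains to pass from wide discs to narrow ones.

\begin{theorem}\label{compare}
For every diffuse measure $\nu$,
\[
S_{r_0}(\rho^-)-S_{r_1}(\rho^-)\ll X/(\log X)^2 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{curves} assuming Theorem \ref{compare}]
Suppose that no $\delta$ works. Then there is a sequence $R\to\infty$ with connected sets $\Gamma$ of diameter $R^{1-o(1)}$, none of whose points is within $R^\theta$ of a prime. Choose $\eps$ so small that Lemma \ref{mean} applies and $4r_0R\le R^\theta$. For the measure $\nu$ of Lemma \ref{tree} we then have $S_{r_0}(\pp)=0$. But $S_{r_0}(\pp)\ge S_{r_0}(\rho^-)\gg X/\log X$, by Lemma \ref{mean} and Theorem \ref{compare}.
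\end{proof}

\begin{proof}[Proof of Theorem \ref{walk} assuming Theorem \ref{curves}]
Choose $\frac25<\theta_1<\theta_2<\min(\theta,1)$ and a large $R_0$. Consider the intersection graph of the discs $B(0,R_0)$ and $B(\pi,|\pi|^{\theta_2})$, where $\pi$ runs over the primes. This graph is locally finite.

Suppose that the component of $B(0,R_0)$ is finite. The outer boundary of the union of its discs is a closed curve $\gamma$ around the origin. No point of $\gamma$ is interior to any disc of the graph. Let $z_0\in\gamma$ have maximal modulus, say $2R\ge R_0$, and follow $\gamma$ from $z_0$ until its distance from $z_0$ first equals $R$. This arc lies in $\{R\le|z|\le2R\}$. By Theorem \ref{curves}, one of its points is within $R^{\theta_1}<|\pi|^{\theta_2}$ of a prime $\pi$, which is a contradiction.

So the component is infinite, and it contains an infinite path. Far enough along this path, $|\pi_{j+1}-\pi_j|\le3|\pi_j|^{\theta_2}\le|\pi_j|^\theta$.
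\end{proof}

\section{A packing lemma}\label{sec:packing}

In the application, each item below is a Hecke polynomial of length $T^{n_i}$ and size $T^{n_i-u_i/2}$. For a finite multiset $S$ of items, $u_S$, $e_S$ and $n_S$ denote sums over $S$, with multiplicity.

\begin{lemma}\label{packing}
Let $I$ be a finite set of items. For $i\in I$ let $u_i,e_i\ge0$ satisfy $e_i\le\frac23$ and $0<n_i:=u_i+e_i\le1$. Let $0\le b\le a$, and suppose that for every multiset $S$,
\begin{align}
u_S<a\ &\Longrightarrow\ e_S\le2-a\ \text{ and }\ 2e_S\le2-a+u_S,\label{A}\\
u_S<b\ &\Longrightarrow\ e_S\le1-b.\label{B}
\end{align}
If $0<u_I\le a+b$ and $n_I>\frac{10}3$, then one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item at least four items have $n_i>\frac23$;
\item $|I|=5$ and every $n_i\le\frac57$;
\item $|I|=6$ and every $n_i\le\frac47$.
\end{enumerate}
\end{lemma}

\begin{proof}
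The hypotheses survive scaling $a$ and $b$ down, so we may assume that $u_I=a+b$. Put
\[
a'=\min(2-a,1),\qquad b'=1-b,\qquad\gamma=\tfrac13+\max(1-a,0).
\]
Then $u_S<a$ implies $e_S\le a'$. Applying this to many copies of one item shows that every $u_i>0$. Every item has $e_i\le b'$, by \eqref{B} if $u_i<b$ and because $n_i\le1$ otherwise. The assumption $n_I>\frac{10}3$ reads
\begin{equation}\label{excess}
e_I>a'+b'+\gamma .
\end{equation}

Call an item \emph{big} if $e_i>\gamma$, and \emph{small} otherwise. Three copies of a big item have $e_S>1$. So a big item has $u_i\ge a/3$, and hence $n_i>a/3+\gamma\ge\frac23$. If there is a big item, then $\gamma<\min(b',\frac23)$, which gives
\begin{equation}\label{ab}
b<\tfrac23a,\qquad a>\tfrac23 .
\end{equation}
Since $|I|\ge4$, we have (i) if there are no small items.

Otherwise let $j$ be a small item with $v:=u_j$ maximal. We claim that
\begin{equation}\label{gap}
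u_S\notin(a-v,a)\cup(b-v,b)\quad\text{for every subset }S\subset I\setminus\{j\}.
\end{equation}
Indeed, $u_S$ lies in one of these intervals exactly when the complement of $S$ in $I\setminus\{j\}$ has its sum in the other. In that event $e_I\le a'+b'+e_j$, contrary to \eqref{excess}. Similarly, every item $i\ne j$ has $u_i<b$, since otherwise $u_{I\setminus\{i,j\}}<a$, while $e_i\le b'$.

We distinguish cases according to whether the following holds:
\begin{equation}\label{exact}
\begin{gathered}
\text{there is a partition }I=A\sqcup B\sqcup\{j,j'\}\text{ with $j'$ small,}\\
u_{j'}=v,\qquad u_A=a-v,\qquad u_B=b-v .
\end{gathered}
\end{equation}

\emph{Case 1: \eqref{exact} fails.} Let $D$ be the set of small items other than $j$, and let $S$ be a set of big items with $u_S<a$. Add the items of $D$ to $S$ one at a time. By \eqref{gap} and the failure of \eqref{exact}, the sum never exceeds $a-v$. Thus $e_{S\cup D}\le a'$, and by \eqref{excess} the set $S$ omits at least two big items.

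Suppose that (i) fails. Then there are exactly three big items, say $1,2,3$, and $u_1+u_2\ge a$. Hence $u_3+u_D\le b-v$, and \eqref{B} gives $n_3+n_D\le1-v$. Therefore $n_I\le3+e_j$. But $v\le b-u_3<a/3$ by \eqref{ab}, so $3e_j\le1$. This contradicts $n_I>\frac{10}3$.

In the remaining cases \eqref{exact} holds. The set $B$ is nonempty, since $u_{j'}<b$. No item has $u_i<v$, for moving it between $A$ and $B$ would violate \eqref{gap}. So all small items have $u_i=v$. Let $e_*$ be the largest $e_i$ among them. As $e_I\le a'+b'+2e_*$, we have $e_*>\frac16$. Taking six copies of this item gives
\begin{equation}\label{six}
v\ge a/6 .
\end{equation}

\emph{Case 2: \eqref{exact} holds and all items are small.} Then $a=kv$ and $b=lv$ with integers $k\ge l\ge2$, and $|I|=k+l$. Let $n=\max n_i$. Apply \eqref{A} to $k-1$ copies, and \eqref{B} to $l-1$ copies, of the longest item. We get
\[
(k-1)n\le2-v,\qquad 2(k-1)n\le2+(2k-3)v,\qquad(l-1)n\le1-v .
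\]
Eliminating $v$ gives
\[
n\le\frac4{2k-1},\qquad n\le\frac{2k-1}{(2k-3)l+1}.
\]
Since $(k+l)n>\frac{10}3$, it follows that
\[
6l\ge4k-4,\qquad(14k-27)l<6k^2-3k-10 .
\]
Together these give $10k^2-73k+84<0$, so $k\le5$. The only solutions are $(k,l)=(2,2),(3,2),(4,2)$. In the first case $n\le\min(1-v,\frac23+v)\le\frac56$, so that $n_I\le\frac{10}3$. The other two give (ii) and (iii).

\emph{Case 3: \eqref{exact} holds and there is a big item.} We show that this is impossible. By \eqref{gap}, a big item has $a/3\le u_i\le b-v$. With \eqref{ab} and \eqref{six} this yields
\[
a\le2b,\qquad 2v<b,\qquad b+v<a .
\]
Choose a maximal subset $A_1\subset A$ with $u_{A_1}<b$, containing a big item if $A$ has one. Put $A_2=A\setminus A_1$. As $A$ has at most two big items, $A_2$ has at most one.

Suppose that $u_{A_2}<b$. Then \eqref{gap} gives $a-v\le2(b-v)$. Applying \eqref{B} to $A_1$, $A_2$, $B$ and $\{j,j'\}$, we find
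\[
n_I\le a+b+4(1-b)\le4-b-v .
\]
Applying the second inequality of \eqref{A} to $A$ and to $I\setminus A$, we find
\[
n_I\le2+\tfrac12a+\tfrac32b\le2+\tfrac52b-\tfrac12v .
\]
Hence $7n_I\le24-6v\le24-a<\frac{70}3$, a contradiction.

So $u_{A_2}\ge b$, and $A_2$ must contain a small item. Maximality and \eqref{gap} force $u_{A_1}=b-v$, so $a-b=u_{A_2}\ge b$. Thus $a=2b$, and $a/6\le v\le b-a/3$ gives $a=6v$, $b=3v$. By \eqref{A}, any multiset with $u_S=5v$ has $e_S\le M:=\min(2-6v,1-v/2)$. This applies to $A$, and also to $I\setminus A$ with one extra small item. Therefore
\[
e_I+e_*\le2M,\qquad e_I\le M+(1-3v)+2e_* .
\]
Eliminating $e_*$ gives $n_I=9v+e_I\le8v+(5M+1)/3$. The right side is largest at $v=\frac2{11}$, where it equals $\frac{109}{33}<\frac{10}3$. This is again a contradiction.
\end{proof}

\section{Decomposing the minorant}\label{sec:decomp}

The treatment of very small primes in the next lemma follows a standard pattern; compare \cite{HB88}.

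\begin{lemma}\label{decomp}
Apart from an error contributing $O(X/\log^2X)$ to $S_{r_0}$ and to $S_{r_1}$, the function $\rho^-$ is, on $X/2\le\N\mf n\le5X$, a combination of convolutions $g_1*\dots*g_m$ with $m\ll1$. The combination is a sum and integral of total weight $\LL^{O(1)}$. Each $g_i$ is $O(\LL)$ and is supported on norms in $[N_i/\LL,N_i\LL]$, and $\prod N_i=X\LL^{O(1)}$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item each $g_i$ is smooth of length $N_i$, or else $N_i\le T^{2/3+o(1)}$;
\item if $\log N_i\gg\log X$, then $\sum g_i(\mf a)\xi(\mf a)\ll N_i\LL^{O(1)}/U$ for $U\le|\xi|\le T$;
\item there are $P$ and $Q$ such that a subset of the factors has $\prod N_i\asymp P$, and all but one of the other factors have $N_i\ll Q$. Either $Q=T^{1/2}$ and $1\le P\le8\sqrt X$, or $(P,Q)\in\mc G$ and one of these other factors has $N_i=Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
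Each term of \eqref{minorant} contains one factor $\rho_Y$ with $T^{1/2}\le Y\le T^{2/3}$. Write $\rho_Y=1*\mu'*\mu''$, where $\mu'$ and $\mu''$ are the restrictions of $\mu$ to products of primes with norms in $[1,Y_0)$ and in $[Y_0,Y)$ respectively. Split $\Psi$ into its dyadic parts. We make three replacements.
\begin{enumerate}
\item Restrict $\mu'$ to norms at most $D_0=X^{1/\log\log X}$.
\item Replace $\mu''$ by $\sum_{j\ge0}(-1)^j\pp[1_{[Y_0,Y)}]^{*j}/j!$. This function is bounded by $1$ and agrees with $\mu''$ on squarefree ideals.
\item When $P>T^{2/3}$, replace $\pp[\psi_P](\mf n)$ by $\Lambda(\mf n)\psi_P(\N\mf n)/\log\N\mf n$.
\end{enumerate}
These change $\rho^-(\mf n)$ by at most $(d(\mf n)\log X)^{O(1)}$. They change it only if $\mf n$ is divisible by an ideal of one of two kinds: a product of primes of norm below $Y_0$, with total norm in $(D_0,D_0Y_0]$, or a proper prime power with norm in $[Y_0^2,16\sqrt X]$. There are $O(X^{1/3})$ such ideals. The sum of their reciprocal norms is $O((\log X)^{1-A})$ for every $A$; for the first kind this is Rankin's trick with exponent $A/\log Y_0$. By Lemma \ref{discs} and Cauchy--Schwarz, the effect on $S_{r_0}$ and $S_{r_1}$ is acceptable.

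Expand $\Lambda$ by \eqref{HB}, and split every variable into dyadic ranges, using $\psi$ for the variables weighted by $1$ or $\log\N$. Discard the ranges incompatible with $\N\mf n\asymp X$ or with the support of $\psi_P$. Only $j\ll(\log\log X)^2$ can occur, so there are at most $\LL$ terms. Next write
\[
\psi_P(u)/\log u=\int h(\tau)u^{-i\tau}\,d\tau,\qquad h(\tau)\ll(1+|\tau|)^{-A},
\]
and truncate at $|\tau|\le U/2$. The error is acceptable by Lemma \ref{discs}, and the variables are now separated.

Finally, merge the prime variables of norm at most $T^{1/10}$ into $O(1)$ blocks, each of length at most $T^{1/5}$. Now (a) holds by construction. Part (b) follows from Lemma \ref{pointwise}, applied to the factor itself or to one prime in the block; the factor from $\mu'$ has length $X^{o(1)}$. In (c), the distinguished subset consists of the factors coming from the prime of size $P$. It is empty, with $P=1$, for the first term of \eqref{minorant}. The one exceptional factor is the $1$ in $\rho_Y$.
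\end{proof}

\section{Applying the packing lemma}\label{sec:apply}

\begin{proof}[Proof of Theorem \ref{compare}]
Suppose that the theorem fails. After passing to a subsequence, one of the convolutions $g=g_1*\dots*g_m$ of Lemma \ref{decomp} satisfies
\begin{equation}\label{fail}
|S_{r_0}(g)-S_{r_1}(g)|\ge X\LL^{-O(1)} .
\end{equation}
Put $F_i(\xi)=\sum g_i(\mf a)\xi(\mf a)$. Fourier inversion on $\mathbb C^\times$ gives
\[
f_r=\frac1{2\pi^2}\sum_k\int\hat f_r(k,t)\phi_{k,t}\,dt,
\]
where $\hat f_r=1+O(r|\xi|)$ and $\hat f_r\ll(1+r|\xi|)^{-A}$. By \eqref{orth},
\[
S_{r_0}(g)-S_{r_1}(g)\ll\sum_\chi\int|\hat f_{r_0}-\hat f_{r_1}|\,|\hat\nu|\,|F_1\cdots F_m|\,dt .
\]
The range $|\xi|>T$ is negligible. The range $|\xi|<U$ contributes $O(r_1U^3X\LL^{O(1)})$, which is $O(X\LL^{O(1)}/U)$. The same bound holds for the frequencies with $|\xi|\ge U$ at which some smooth factor has $|F_i|<N_i|\xi|^{-3}$.

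We split the remaining frequencies according to the dyadic sizes of $\hat\nu$ and of each $F_i$, ignoring values below $X^{-2}$. By \eqref{fail} we obtain a well-spaced set $\Omega$ of them on which $|\hat\nu|\asymp\lambda$ and $|F_i|\asymp\delta_iN_i$, with
\begin{equation}\label{level}
|\Omega|\,\lambda\,\delta_1\cdots\delta_m\ge\LL^{-O(1)} .
\end{equation}
Along a further subsequence, $m$ and the types of the factors are fixed, and
\begin{gather*}
N_i=T^{n_i+o(1)},\qquad\delta_i=T^{-u_i/2+o(1)},\qquad|\Omega|=T^{a+o(1)},\qquad|\Omega|\lambda^2=T^{b+o(1)},\\
P=T^{x+o(1)},\qquad Q=T^{y+o(1)} .
\end{gather*}
Let $I=\{1,\dots,m\}$ and $e_i=n_i-u_i$. Then $u_i\ge0$, $n_I=c$, $a\ge0$ and $b\le a$. Also \eqref{level} gives
\begin{equation}\label{bad}
u_I\le a+b .
\end{equation}
For a fixed multiset $S$, the product $\prod_{i\in S}F_i$ has coefficients of size $T^{o(1)}$. The three parts of Lemma \ref{large} give
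\begin{equation}\label{three}
a\le\max(u_S,\,2-e_S),\qquad a\le\max(u_S,\,u_S+2-2e_S),\qquad b\le\max(u_S,\,1-e_S).
\end{equation}

\emph{Step 1: every factor has $e_i\le\frac23$ and $n_i\le1$.} For factors that are not smooth, this follows from Lemma \ref{decomp}(a). For a smooth factor, Lemma \ref{smooth} gives $e_i\le\frac23$ and $b\le1-e_i$. If $n_i>1$, the first bound in \eqref{three} with $S=I\setminus\{i\}$ yields
\[
a+b\le\max(u_I+1-n_i,\ u_I+3-c)<u_I,
\]
contrary to \eqref{bad}.

\emph{Step 2: some factor has $n_i>0$ and $u_i>0$.} Suppose not. Then every $n_i\le\frac23$, by Step 1. Among the factors with $n_i>0$ we can therefore choose disjoint sets $S$ and $S'$ with $1<n_S,n_{S'}\le\frac53$. Since $c>\frac{10}3$, some factor with $n_i>0$ is left over.

The coefficients of $\prod_SF_i$ have square sum at most $\LL^{O(1)}\prod_SN_i$. When Lemma \ref{large}(b) is applied to this product, the second term in the bracket is $o(1)$, because $n_S>1$ and $u_S=0$. Hence $|\Omega|\prod_S\delta_i^2\le\LL^{O(1)}$, and the same holds for $S'$. We bound the leftover factor by Lemma \ref{decomp}(b) and all other factors trivially. This gives $|\Omega|\delta_1\cdots\delta_m\le\LL^{O(1)}/U$, contrary to \eqref{level}.

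\emph{Step 3: the exceptional configurations do not occur.} Delete the factors with $n_i=0$. Replace $(u_i,e_i)$ by $(n_i,0)$ whenever $e_i<0$, and replace $b$ by $\max(b,0)$. Then \eqref{bad} persists, and $u_I>0$ by Step 2. The conditions \eqref{A} and \eqref{B} follow from \eqref{three}, applied to the part of $S$ on which $e_i>0$. So one of the conclusions of Lemma \ref{packing} holds.

By Lemma \ref{decomp}(c), some $r\ge0$ of the items have total length $x\le c/2$. All but at most one of the other items have length at most $y\le\frac23$. Moreover, either $y=\frac12$, or $(x,y)$ comes from $\mc G$. In the latter case $r\ge1$ and one item has length exactly $y$. In both cases $(x,y)\notin\mc T$.

Since $c/2<2$, at most $2+1$ items are longer than $\frac23$. This rules out (i).

In case (ii) we have $x\le\frac57r$. Also $\frac c2\le c-x\le\frac57(5-r)$, so $r\le2$. Adding up the lengths gives $c\le x+\frac57+(4-r)y$. For $r=0$ we have $x=0$ and $y=\frac12$, and this inequality is false. For $r=1,2$ it places $(x,y)$ in one of the first two triangles in \eqref{triangles}.

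In case (iii) we have $x\le\frac47r$ and $y\le\frac47$, and in the same way $r\le3$ and $c\le x+\frac47+(5-r)y$. This is false for $r=0$. For $r=1,2,3$ it places $(x,y)$ in one of the last three triangles.

Each case contradicts $(x,y)\notin\mc T$. This proves Theorem \ref{compare}, and with it Theorems \ref{walk} and \ref{curves}.
\end{proof}

\end{document}
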